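\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\PP}{{\mathbb P}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\TT}{{\mathcal T}}
\newcommand{\XX}{{\mathcal X}}
\newcommand{\Ga}{\Gamma}
\newcommand{\ep}{\varepsilon}
\newcommand{\sm}{\setminus}
\renewcommand{\phi}{\varphi}
\newcommand{\claim}[2]{\par\medskip\noindent{\it Claim #1:\ \ #2}
\par\medskip\noindent{\it Proof of Claim #1:\/} }

\title[Hyperbolic surfaces of geometric genus zero]
{Simply connected hyperbolic surfaces\\ of geometric genus zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct simply connected surfaces of general type with $p_g=0$ and
$K^2=1$ that contain no rational or elliptic curves. By a recent theorem of
Guo, Hou and Xie, they are Kobayashi hyperbolic. Thus a hyperbolic surface can
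be homeomorphic to a del Pezzo surface, and a hyperbolic fourfold can be
diffeomorphic to a Fano manifold.
\end{abstract}

\maketitle

The first simply connected compact hyperbolic surfaces were found by Brody and
Green \cite{BG} in $\PP^3$. By the work of Clemens \cite{Cl} and Xu \cite{Xu},
a very general surface of degree at least $5$ in $\PP^3$ has no rational or
elliptic curves, that is, no curves of geometric genus $0$ or $1$. In a recent
preprint, Guo, Hou and Xie \cite[Theorem 1.1]{GHX} prove that every
nonconstant entire curve on a smooth projective surface of general type lies
in a rational or elliptic curve. They deduce that a general quintic, which has
$K^2=5$ and $p_g=4$, is Kobayashi hyperbolic. The other simply connected
hyperbolic surfaces known to us, such as the double planes of Liu \cite{Li},
also carry holomorphic $2$-forms.

A simply connected projective surface with $p_g=0$ is homeomorphic to a
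rational surface. The first example of general type is due to Barlow
\cite{Ba}; see \cite{LP,RTU} for others. Catanese and LeBrun \cite{CL} showed
that the $(-2)$-curves of Barlow's surface disappear under deformation.
Hyperbolic surfaces with $p_g=0$ do occur among quotients of the ball and the
bidisc, but they owe this property to their universal covers. As far as we
know, it has remained open whether a simply connected surface with $p_g=0$ can
be hyperbolic, and even whether it can be free of rational curves. In this
note we answer both questions affirmatively, with the smallest possible value
$K^2=1$.

We smooth a non-normal surface, as is done for Gorenstein Godeaux surfaces in
\cite{FFP}. To control curves we use the technique of Shiffman and Zaidenberg
\cite{SZ}: the limit surface is ruled, and Hurwitz's theorem keeps limit
curves away from all but finitely many points of the double curve. Our ruling
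has a Euclidean orbifold as its base. This suffices for rational curves.
Elliptic curves require in addition variational arguments of the kind
introduced in \cite{Cl,Xu}.

\medskip
The limit surface is built from the function and the involution
$$f(x)=x+\frac7x-\frac7{2x^2}\;,\qquad \iota(x)=2+\frac1{2x-4}\;.$$
The critical points of $f$ are $0$ and the roots $c_1,c_2,c_3$ of
$x^3-7x+7$. We number the roots modulo $3$ so that $c_{i-1}=3c_i^2+4c_i-14$.
The fiber of $f$ over $v_i=f(c_i)$ is $2c_i+d_i$, where
$$d_i=\tfrac12(7-c_i-c_i^2)\;,\qquad v_i=\tfrac12(7+3c_i-c_i^2)\;.$$
Since $(3x^2+4x-16)(3-x-x^2)\equiv1$ modulo $x^3-7x+7$, we have
$\iota(c_i)=d_{i+1}$. The fixed points of $\iota$ are
$P_{1,2}=2\pm1/\sqrt2$, and $f(P_{1,2})=33/7\pm\sqrt2/14$.

In $\PP^1\times\PP^1$, with coordinates $(x,t)$, we blow up the three points
$(c_i,v_i)$ with weights $(1,3)$ and contract the proper transforms of the
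lines $t=v_i$. We call the resulting surface $Y$, and we let
$\Ga\subset Y$ be the proper transform of the graph of $f$. We identify $\Ga$
with the $x$-line. Finally, $X_0$ is obtained from $Y$ by gluing each point
$x\in\Ga$ to $\iota(x)$. Its double curve is $D=\Ga/\iota\simeq\PP^1$.

\medskip\noindent{\bf Theorem.} {\it The surface $X_0$ has a $\Q$-Gorenstein
smoothing whose very general fiber $X$ contains no rational or elliptic
curve. The surface $X$ is simply connected, $K_X$ is ample, $K_X^2=1$ and
$p_g(X)=0$.}

\medskip\noindent{\bf Corollary.} {\it The surface $X$ is Kobayashi
hyperbolic and is homeomorphic to a del Pezzo surface $X'$ of degree $1$. For
$k\ge2$, the hyperbolic manifold $X^k$ is diffeomorphic to the Fano manifold
$(X')^k$.}

\medskip
The hyperbolicity follows from the theorem, the result of \cite{GHX} quoted
above, and Brody's theorem \cite{Br}. This is our only use of \cite{GHX}. The
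rest of the corollary follows as in \cite{CL}. Both $X$ and $X'$ have an odd
intersection form of signature $(1,8)$. So they are homeomorphic by
\cite{Fr} and $h$-cobordant by \cite{Wa}, and the $h$-cobordism theorem
applies to their powers.

\begin{proof}[Proof of the theorem]
Put $\omega=e^{2\pi i/3}$. Over a disc about $v_i$, the substitution
$t-v_i=w^3$, $x-c_i=w\zeta$ presents $Y$ as the quotient of
$\mbox{disc}\times\PP^1$ by $(w,\zeta)\mapsto(\omega w,\omega^{-1}\zeta)$.
Thus $t:Y\to\PP^1$ has triple fibers $3E_i$ over the $v_i$, and the singular
points of $Y$ are the six points $c_i,d_i\in\Ga$. There $(Y,\Ga)$ is the
quotient of $(\C^2_{u,z},\{u=0\})$ by $\mu_3$, with weights $(2,1)$ at $c_i$
and $(1,1)$ at $d_i$. The local intersection numbers of $E_i$ with $\Ga$ are
$2/3$ at $c_i$ and $1/3$ at $d_i$.

Let $F$ be a general fiber of $t$, let $H$ be the proper transform of a
general line $x=\mbox{const}$, and let $E=E_1+E_2+E_3$. The Picard number of
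$Y$ is $2$, we have $H^2=H\cdot F=1$ and $F^2=0$, and
\begin{equation}\label{classes}
K_Y\sim-2H-2F+3E\;,\qquad \Ga\sim3H+F-2E\;,\qquad E\equiv F\;.
\end{equation}
Hence $\Ga^2=3$, and $K_Y+\Ga\equiv H\equiv(\Ga+F)/3$ is ample. The involution
$\iota$ preserves the different $\frac23\sum(c_i+d_i)$. By Koll\'ar's gluing
theorem \cite[Theorem 5.13]{Ko}, $X_0$ is a projective semi-log-canonical
surface with $K_{X_0}$ ample. It has $K_{X_0}^2=1$ and
$\chi(\OO_{X_0})=\chi(\OO_Y)+\chi(\OO_D)-\chi(\OO_\Ga)=1$.

Along $D$, the surface $X_0$ is given by $uv=0$ in $\C^3_{u,v,z}$, except at
five points. At the common image $q_i$ of $c_i$ and $d_{i+1}$, it is the
quotient of $uv=0$ by $\mu_3$ with weights $(1,2,1)$. The images of $P_1,P_2$,
which we denote by the same letters, are pinch points $r^2=zy^2$. There $y$
and $s=r/y$ are coordinates on $Y$, with $z=s^2$ and $\Ga=\{y=0\}$.

Let $\TT^1$ be the sheaf of first order $\Q$-Gorenstein deformations of $X_0$.
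It is a line bundle on $D$ away from the pinch points, where its stalk is
$\C\{z\}\oplus\C y$. So its torsion has length $2$, and the quotient by the
torsion is a line bundle $M$. Let $N$ be the orbifold normal bundle of $\Ga$,
which has degree $3$. Away from $P_1,P_2$, the pullback of $M$ to $\Ga$ is
$N\otimes\iota^*N$. The factors $r\pm sy$ of the pinch equation restrict to
$\pm2sy$ on the two branches, so on all of $\Ga$ the pullback is
$N\otimes\iota^*N(2P_1+2P_2)$. Therefore $\deg M=5$, $h^0(\TT^1)=8$ and
$H^1(\TT^1)=0$.

\claim{1}{There is a projective $\Q$-Gorenstein deformation $\XX\to(S,0)$ of
$X_0$, over a smooth variety $S$, for which $T_0S\to H^0(\TT^1)$ is an
isomorphism.}
The index one covers of $X_0$ are hypersurfaces, and $H^1(\TT^1)=0$. By the
local-to-global sequence of \cite[\S3]{Ha}, it is enough to prove that
$H^2(T_{X_0})=0$. Indeed, the versal $\Q$-Gorenstein deformation then has a
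smooth base, whose tangent space maps onto $H^0(\TT^1)$. It is algebraizable
since $K_{X_0}$ is ample, and we take a slice.

Let $\mathcal A$ be the $\iota$-anti-invariant part of the direct image on $D$
of $T_\Ga(-\sum(c_i+d_i))$. Then $h^1(\mathcal A)=3-2=1$. The direct image of
$T_Y(-\log\Ga)$ maps onto $\mathcal A$, and the kernel is a subsheaf of
$T_{X_0}$ which coincides with it off $D$. The group $H^2(T_Y(-\log\Ga))$
vanishes by Serre duality, because $\Omega^1_Y(\log\Ga)\otimes K_Y$ restricts
to $\OO(-2)\oplus\OO(-1)$ on a general fiber $F$. It remains to show that
$H^1(T_Y(-\log\Ga))\to H^1(\mathcal A)$ is nonzero.

For this we vary the $c_i$ subject to $c_1+c_2+c_3=0$. If $e_2,e_3$ are their
elementary symmetric functions, we construct $(Y,\Ga)$ from
$f=x-e_2/x+e_3/(2x^2)$. This gives a locally trivial deformation, with
$d_i=-e_3/(2c_i^2)$. If an involution exchanges $c_i$ and $d_{i+1}$ for all
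$i$, then the determinant with rows $(1,\,c_i+d_{i+1},\,c_id_{i+1})$ vanishes.
Up to a unit, this determinant equals
$$(c_1-c_2)(c_2-c_3)(c_3-c_1)\,(c_1^2c_2+c_2^2c_3+c_3^2c_1+c_1c_2c_3)\;.$$
The last factor is a cubic form on the projective line $\sum c_i=0$. The
cyclic permutations of our triple give three distinct zeros, which are
therefore simple. So $\iota$ does not survive to first order, and our
deformation has nonzero image in $H^1(\mathcal A)$. This proves Claim 1.

\medskip
For coordinates $\sigma_1,\dots,\sigma_8$ on $S$ and for $a\in\C^8$ with
$a_1a_2\ne0$, we let $X_\tau$ denote the fiber over
$$\sigma(\tau,a)=(\tau a_1,\tau a_2,\tau^2a_3,\dots,\tau^2a_8)\;.$$

\claim{2}{The $\sigma_i$ can be chosen so that the following hold.
\begin{enumerate}
\item[(a)] Near a point of $D\sm\{P_1,P_2\}$, the surface $X_\tau$ is given by
\begin{equation}\label{node} uv=\tau^2g(z)\;,\end{equation}
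taken modulo $\mu_3$ at the $q_i$. Near $P_i$ it is given by
\begin{equation}\label{pinch} r^2=zy^2+2\ep y+G(z)\;,\qquad \ep=\tau a_i\;,
\end{equation}
and $u,v=zy+\ep\pm r\sqrt z$ satisfy \eqref{node} with
$\tau^2g=\ep^2-zG$. The functions $g,G$ and the coordinates are holomorphic in
$(\tau,a)$. The coordinates differ by $O(\tau^4)$ from holomorphic functions
on $\XX$ or on its index one cover.
\item[(b)] On overlaps, up to interchanging $u$ and $v$, we have
$\tilde u=Au+A'v+O(\tau^2)$. On $D$ the coefficient $A'$ vanishes and the $A$
are transition functions of $N(2P_1+2P_2)$.
\item[(c)] For $\tau=0$, the functions $g$ define a section $g_a$ of
$M(P_1+P_2)\simeq\OO_D(7)$, and $a\mapsto g_a$ is locally biholomorphic.
\end{enumerate}}
At $P_i$, the description of $\TT^1$ lets us bring the equation of $\XX$,
order by order, to the form
$$\Phi:=r^2-zy^2-2\ep_i(\sigma)y-G(z,\sigma)=0$$
modulo terms of order $6$ in $\sigma$. We take $\sigma_1=\ep_1$ and
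$\sigma_2=\ep_2$, and we choose $\sigma_3,\dots,\sigma_8$ with differentials
vanishing on the torsion of $\TT^1$. Then $G=O(\tau^2)$, and away from the
pinch points the (equivariant) Morse lemma gives \eqref{node}.

The partial derivatives of $\Phi$ in $r,y,z$ generate an ideal containing
$$z^2(y^2+G')-(zy+\ep)(zy-\ep)=\ep^2+z^2G'\;,$$
which is $\tau^2$ times a unit. So $\tau^2=d\Phi(V)$ for a holomorphic vector
$V$. To absorb the remainder $\tau^6R$, we add $\tau^4hV$ to $(r,y,z)$. The
equation for $h$ has the form $h+\tau^2h^2(\cdots)=R$, and the implicit
function theorem solves it. This gives (a).

The ideal $(u,v,\tau^2g,\tau^2g')$ defines the singular scheme of the family,
so it does not depend on the chart. As $u=2s^2y$ on $Y$ near $P_i$, we obtain
(b). Comparing the equations of two charts at $u=v=0$, we see that for
$\tau=0$ the function $g$ transforms like $uv$. So it defines a section $g_a$
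of $M(P_1+P_2)$. This section is a quadratic expression in $a_1,a_2$ plus
$\sum_{i\ge3}a_ig_i$, where $g_3,\dots,g_8$ is a basis of $H^0(M)$. Its value
at $P_i$ is $a_i^2$. This gives (c), and Claim 2 is proved.

\medskip
We now fix a very general $a$. By (c), the zeros $p_1,\dots,p_7\in D$ of $g_a$
are algebraically independent over $\Q$. In particular they are simple and
differ from the $P_i$ and the $q_i$. Hence $X_\tau$ is smooth for small
$\tau\ne0$. Its canonical class is ample, and $K^2=\chi(\OO)=1$.

\claim{3}{$X_\tau$ is simply connected, and hence $p_g(X_\tau)=0$.}
The loops $z=\mbox{const}$, $|u|=\mbox{const}$ on \eqref{node} are all freely
homotopic, up to orientation. They are contractible, because near $p_k$ the
surface \eqref{node} is a graph over the $(u,v)$-plane. They generate the
fundamental groups of the other local pieces \eqref{node}, where at $q_i$ we
use the $\mu_3$-cover. The same holds for \eqref{pinch}, which is fibered in
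annuli over $z\ne0$ and has a reduced smooth fiber over $z=0$. So any covering
of $X_\tau$ is trivial on these connected local pieces. It is therefore
induced by an orbifold covering of $X_0$, with orbifold points $q_i$ of order
$3$.

The map $\pi_1^{\rm orb}(\Ga)\to\pi_1^{\rm orb}(D)$ is onto, since $\Ga\to D$
is a double cover branched at the ordinary points $P_1,P_2$. By van Kampen's
theorem, $\pi_1^{\rm orb}(X_0)$ is then a quotient of
$$\pi_1^{\rm orb}(Y)=\langle\gamma_1,\gamma_2,\gamma_3\mid
\gamma_i^3=\gamma_1\gamma_2\gamma_3=1\rangle\simeq\Z[\omega]\rtimes\mu_3\;.$$
Small loops in $\Ga$ about $c_i$ and $d_{i+1}$ represent conjugates of
$\gamma_i^2$ and $\gamma_{i+1}$, and the gluing identifies these loops. In the
abelianization of the quotient we thus have $\gamma_i=\gamma_i^8$, so
$\gamma_i=1$. A solvable group with trivial abelianization is trivial. This
proves Claim 3.

\medskip
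Suppose now that a very general fiber of $\XX$ contains a rational or elliptic
curve. Nonconstant maps from smooth curves of genus $\le1$ to the fibers form
countably many algebraic families, so one of these families dominates $S$.
After shrinking its base, we may assume that the base is smooth over $S$. As
$a$ is very general, the family contains maps $\phi_j:C_j\to X_{\tau_j}$ with
$0\ne\tau_j\to0$. Each $\phi_j$ deforms along every tangent direction of $S$.
We pass to a subsequence converging to a nonconstant stable map
$\phi:C\to X_0$. The convergence is locally uniform away from the nodes of
$C$.

Let $\Sigma\subset\Ga$ consist of $P_1,P_2$ and the $14$ points over the
$p_k$. The function $f$ is injective on $\Sigma$, and $f(\Sigma)$ contains no
critical value. A component of $C$ which is not mapped into $D$ will be
regarded as mapping to $Y$. At a point $b$ of such a component, other than a
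node of $C$, the following hold.
\begin{enumerate}
\item[i)] If $\phi(b)\in\Ga$, then $\phi(b)\in\Sigma$.
\item[ii)] If $\phi(b)$ lies over $p_k$, then the order of contact $\kappa(b)$
with $\Ga$ is at most the multiplicity of $z\circ\phi$ at $b$.
\item[iii)] If $\phi(b)=P_i$, then $\kappa(b)$ is even.
\end{enumerate}
Indeed, where $g\ne0$ the functions $u\circ\phi_j$ and $v\circ\phi_j$ have no
zeros, so i) follows from Hurwitz's theorem. This applies also at $q_i$, since
$\mu_3$ acts freely on \eqref{node} and discs lift. Near $p_k$, the zeros of
$u\circ\phi_j$ are among those of $g(z\circ\phi_j)$, which gives ii). Near
$P_i$ we choose $\sqrt g$ with $\sqrt g(0)=a_i$ and write
$$r^2=\Big(y+\frac{\ep-\tau\sqrt g}{z}\Big)\big(zy+\ep+\tau\sqrt g\big)\;.$$
The two factors have no common zero. So the first one has only zeros of even
order along $\phi_j$. It tends to $y$, which gives iii).

By i), such a component avoids the singular points of $Y$ away from the nodes.
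Thus, if $t\circ\phi$ is nonconstant on it, the multiplicities of $t\circ\phi$
over $v_1,v_2,v_3$ are divisible by $3$, except possibly at nodes. Lifting
discs shows the same for a component mapped onto $D$, with $q_1,q_2,q_3$ in
place of the $v_i$. In both cases, if the component has genus $\gamma$ and
carries $\nu$ branches of nodes, the Riemann--Hurwitz formula gives
\begin{equation}\label{RH} 2\gamma-2\ge-\tfrac23\nu\;.\end{equation}
If $\gamma=1$ and $\nu=0$, then these multiplicities all equal $3$ and there
is no other ramification.

\claim{4}{$C$ is a smooth elliptic curve.}
Consider a rational component with $\nu\le2$. It is not contracted, by
stability, so by \eqref{RH} it covers a fiber of $t$. Every fiber contains at
least two points of $\Ga\sm\Sigma$. By i), we have $\nu=2$, the fiber contains
exactly two such points, and the component is a cyclic cover branched only
over them. The numbers $2\gamma-2+\nu$ of all components are therefore
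nonnegative, and their sum is $2p_a(C)-2\le0$. So $C$ is either a smooth
elliptic curve or a cycle of such cyclic covers.

Suppose that $C$ is a cycle. A node is the limit of annuli in $C_j$ on which
$u^3$ and $v^3$ have no zeros and have opposite winding numbers. It follows
that the two branches at the node are mapped to points $x$ and $\iota(x)$ of
$\Ga$, with equal intersection numbers with $\Ga$. There are four kinds of
fibers to consider.

A fiber through $P_i$ would have contact of order $1$ there, contrary to iii).

Take a fiber through a point $p\in\Sigma$ over $p_k$, and let $x\ne p$ be
another point of $\Ga$ on it. The next fiber passes through $\iota(x)$. By
algebraic independence, it must contain $p$ or $\iota(p)$. In the first case
$f\circ\iota=f$, as $x$ is transcendental. In the second case the map
$(f,f\circ\iota)$ is not birational onto its image. Since $\deg f$ is prime,
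$f\circ\iota$ is in either case a M\"obius transform of $f$. This is false,
because $\iota(c_1)=d_2$ is not a critical point of $f$.

The fiber over $\infty$ would be adjacent to the fiber over
$f(\iota(\infty))=37/8$, which contains three points of $\Ga\sm\Sigma$.

Only the $E_i$ remain. A cover of $E_i$ of degree $l$ has intersection number
$2l/3$ at $c_i$. So it is followed by a cover of $E_{i+1}$ of degree $2l$, and
the cycle cannot close. This proves Claim 4.

\medskip
In particular the $C_j$ have genus $1$, and rational curves are already
excluded.

\claim{5}{$\phi(C)\not\subset D$.}
Otherwise $C\to D$ is an unramified orbifold covering. Let
$C'=C\times_D\Ga$. This is a smooth connected double cover of $C$. Both
curves, with their maps to $D$, are defined over $\Qb$. Ordering the pair
$u,v$ defines double covers $C_j'\to C_j$ converging to $C'$, on which the
local functions $u$ are holomorphic.

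Cover $C$ by finitely many discs, and let $R_j$ be the supremum of all the
$|u|$ over the corresponding discs in $C_j$. By \eqref{node}, $\tau_j/R_j$ is
bounded. By Claim 2(b), the supremum over a slightly smaller covering is
comparable to $R_j$, and a subsequence of $u/R_j$ converges to a nonzero
section of the pullback of $N(2P_1+2P_2)$ to $C'$. The product of this section
with its conjugate is nonzero, and by \eqref{node} it is a constant multiple
of $g_a$. Hence its divisor $Z$ consists of one point of $C'$ above each point
of $\phi^{-1}\{p_1,\dots,p_7\}$.

Let $z$ be a global coordinate on $D$, defined over $\Qb$, with $z(P_1)=0$ and
$z(P_2)=\infty$. Let $\vartheta\ne0$ be a holomorphic $1$-form on $C$, and let
$\mathcal L$ be the space of functions on $C$ whose poles are bounded by those
of $z$. The forms $h\vartheta/\sqrt z$ with $h\in\mathcal L$ are holomorphic
on $C'$. The class of $Z$ is defined over $\Qb$. We differentiate its
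Abel--Jacobi image by a derivation of $\C$ which moves $p_k$ and fixes the
other six points. This gives
$$\sum_{b\in\phi^{-1}(p_k)}\pm\,\frac{h\vartheta}{dz}(b)=0\qquad
(h\in\mathcal L)\;,$$
where the signs record the points of $Z$. The dimension of $\mathcal L$ equals
the number of points $b$, and only the multiples of $z-z(p_k)$ vanish at all
of them. So there is just one linear relation among the values $h(b)$. The
residue theorem for $h\vartheta/(z-z(p_k))$ gives this relation with all signs
equal. Consequently $Z$ is the pullback of a divisor $Z_0$ on $\Ga$, made up
of one point over each $p_k$.

The orbifold bundle $N(2P_1+2P_2-Z_0)$ has degree $0$, so it corresponds to a
unitary character of $\pi_1^{\rm orb}(\Ga)$. This character is trivial on
$\pi_1(C')$, which contains the kernel of
$\pi_1^{\rm orb}(\Ga)\to\pi_1^{\rm orb}(D)$. It must therefore take the same
value on the loops about $c_i$ and $d_{i+1}$. But $N$ has weights $2$ and $1$
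at these points. This contradiction proves Claim 5.

\medskip
By i), the curve $\phi(C)$ lies in the smooth locus of $Y$ and is not a fiber.
Let $B$ be its normalization. The argument for \eqref{RH} applies to $B$. So
$B$ is elliptic, $C\to B$ is unramified, and $t:B\to\PP^1$ has multiplicity
$3$ over the $v_i$ and no other ramification. In particular $(B,t)$ is defined
over $\Qb$. We put
$$n=\deg(t|B)\in3\Z\;,\qquad e=\deg(x|B)\;.$$
On $B$ we have $3E\sim3F$ and $2E-2F\sim K_B\sim0$. So $E\sim F$, and
\eqref{classes} gives
\begin{equation}\label{onB}
K_Y+\Ga\sim H\;,\qquad \Ga\sim3H-F\qquad\mbox{on }B\;.
\end{equation}
Near $\Sigma$, both $t|B$ and $t|\Ga$ are unramified. Hence $\kappa(b)=1$ over
the $p_k$, by ii). By iii), $s$ is a coordinate on each branch through $P_i$,
and this branch has the form
$$y=A_bs^{\kappa(b)}+\cdots\;,\qquad A_b\ne0\;.$$
Let $Z_k\subset B$ be the set of points over $p_k$.

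\claim{6}{If $Z_k\ne\emptyset$, then $|Z_k|\ge e$. If equality holds, then
$Z_k\sim H$.}
Let $\partial$ be a derivation of $\C$ which moves $p_k$ and fixes the other
six points. It acts on the function field of $B$, with $\partial t=0$. Then
$\partial x$ is a section of $x^*T_{\PP^1}=\OO_B(2H)$. It vanishes on $E$,
where $x$ takes the values $c_i$ at algebraic points. Now differentiate the
equation $f(x)-t$ of $\Ga$. The points of $\Ga|B$ outside $Z_k$ are fixed by
$\partial$, so $\partial x$ vanishes there to order at least $\kappa(b)$. The
points of $Z_k$ are simple zeros which move, so $\partial x\ne0$ there. Thus
$2H-E-(\Ga|B-Z_k)\sim Z_k-H$ is equivalent to an effective divisor. This
proves Claim 6.

\medskip
Since $\deg\Ga|B=3e-n<3e$, at most two of the $Z_k$ are nonempty. The pinch
points cannot be moved, and for them we use the deformations of the maps
$\phi_j$.

\claim{7}{Suppose that $B$ passes through $P_1$ or $P_2$. Let $\kappa$ be the
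largest order of contact at these two points, let $P$ be one of them at which
it is attained, and let $Z$ be the set of $b\in B$ over $P$ with
$\kappa(b)=\kappa$. Then $2|Z|\ge e$. If equality holds, then $2Z\sim H$ and
the coefficients $A_b$, $b\in Z$, are all equal.}
We work on $C$ and usually omit the index $j$. Choose small discs $\Delta_b$
about the points of $\phi^{-1}(D)$, and corresponding discs in $C_j$. Let $b$
lie over a pinch point. Since $z\circ\phi=s^2$, there are coordinates $w$ on
the discs in $C_j$, converging to $s$, in which
$$z\circ\phi_j=w^2-\rho_b^2\;,\qquad \rho_b\to0\;.$$
On $C_j$ we write $s=\sqrt{w^2-\rho_b^2}$, taking the branch close to $w$ on
$\partial\Delta_b$. We first show that
\begin{equation}\label{rho}
\rho_b^{\kappa(b)+2}/\ep\ \longrightarrow\ 2^{\kappa(b)+1}/A_b\;.
\end{equation}
Put $l=\kappa(b)+2$. The function $u=zy+\ep+sr$ has no zeros, and on
$\partial\Delta_b$ it tends to $2s^2y$, which has winding number $l$. Hence
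$\rho_b\ne0$. The double cover of $\Delta_b$ defined by $s$ is then an annulus
with coordinate $\zeta=w+s$ and involution $\zeta\mapsto\rho_b^2/\zeta$. The
function $u/(\tau\sqrt g)$ equals $1$ at $\zeta=\rho_b$, and the involution
takes it to its inverse. So it equals $(\zeta/\rho_b)^l\exp h$, where $h$ is
odd under the involution. The Laurent series of $h$ thus has no constant term.
Averaging the logarithm of
$$\frac{a_i\,u}{\zeta^l\sqrt g}=\frac{\ep}{\rho_b^l}\exp h$$
against $d\zeta/\zeta$ over $\partial\Delta_b$ gives
$\ep/\rho_b^l\to2^{1-l}A_b$, which is \eqref{rho}.

Next we vary $a$ in a direction $\alpha\in\C^8$, which may depend on $j$ but
is bounded. We denote the derivative by a dot and put $\xi=\dot\sigma$. Then
$|\xi|=O(\tau)$, and $|\xi|=O(\tau^2)$ if $\alpha_1=\alpha_2=0$. For each $k$
with $Z_k\ne\emptyset$, we require that $\alpha$ fix the zero of $g$ in the
chart at $p_k$. Then $\lambda=\dot g/g$ is holomorphic and bounded in all the
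charts centered on $\phi(C)\cap D$. In these charts $\xi$ has holomorphic
lifts $W_b$, tangent to the family. At $p_k$, if the branch lies in $v=0$, we
take $W_b=\xi+\lambda v\,\partial_v$. At $P_i$ we have
$\dot\ep=\lambda(0)\ep/2$, and we take
$$W_b=\xi+\frac\lambda2\,r\,\partial_r+
\Big(\frac\lambda2\cdot\frac{zy+\ep}z-\frac{\dot\ep}z\Big)\partial_y\;.$$
Away from $D$ the map $\XX\to S$ is a submersion. There $\xi$ has a
$C^\infty$ lift $W_0$ of type $(1,0)$, whose $C^1$ norm on compact sets is
$O(|\xi|)$.

Since $\phi_j$ deforms in the direction $\xi$, there are local holomorphic
lifts $V$ of $\xi$ along $\phi_j$ which agree modulo vectors tangent to $C_j$.
Let $\eta$ be a section of $\phi^*(K_Y+\Ga)\simeq\OO_C(H)$. This bundle has
positive degree, so $\eta$ is a limit of sections $\eta_j$ of
$\phi_j^*K_{X_\tau}$. Contracting $\eta_j$ with $V-W_b$ and restricting to
$C_j$ gives a well-defined holomorphic $1$-form on $\Delta_b$. Contracting
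with $V-W_0$ gives a $1$-form outside the discs, with differential $O(|\xi|)$.
By Stokes' theorem,
$$\sum_b\int_{\partial\Delta_b}\eta_j(W_b-W_0,\,\cdot\,)=O(|\xi|)\;.$$
On a circle near $p_k$, the functions $u,z$ are coordinates on $X_\tau$, and
we see that $W_b-W_0=O(|\xi|)$. On a circle near $P_i$ we use the coordinates
$y,z$, and we identify $\eta_j$ with its coefficient in the frame
$dy\wedge dz/r$. There $(zy+\ep)/r=s+O(\tau^2)$. Since $dz=2s\,ds$, we obtain
\begin{equation}\label{stokes}
\sum_{\phi(b)\in\{P_1,P_2\}}\int_{\partial\Delta_b}\eta_j\,\lambda(z)\,ds
=O(|\xi|+|\tau|^2)\;.
\end{equation}
We collapse the contour to $w=\rho_b\cos\theta$, $s=i\rho_b\sin\theta$. The
term of \eqref{stokes} belonging to $b$ becomes
\begin{equation}\label{term}
\pi i\,\rho_b^2\,\lambda(0)\big(\eta_j'(0)+O(\rho_b^2)\big)
-\frac{\pi i}4\,\rho_b^4\,\lambda'(0)\,\eta_j'(0)+O(\rho_b^6)\;.
\end{equation}

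We may prescribe $\lambda(0)$ and $\lambda'(0)$ at both pinch points. Indeed,
together with the conditions at the $p_k$, these are at most six linear
conditions on $\alpha$. For $\tau=0$ they are independent, by Claim 2(c) and
interpolation in $\OO_D(7)$. So they have bounded solutions for small $\tau$.
We take $(\lambda(0),\lambda'(0))=(0,0)$ at the pinch point other than $P$. At
$P$ we take first $(1,0)$ and then $(0,1)$. For the second choice
$\alpha_1=\alpha_2=0$.

Put $\varrho=|\tau|^{2/(\kappa+2)}\ge|\tau|^{1/2}$, and let $\tilde Z$ be the
preimage of $Z$ in $C$. By \eqref{rho}, all the $\rho_b^2$ are $O(\varrho)$,
and those with $\kappa(b)<\kappa$ are $o(\varrho)$. Along a subsequence,
$\rho_b^2/\varrho\to\theta_b\ne0$ for $b\in\tilde Z$. We divide
\eqref{stokes} by $\varrho$ for the first choice and by $\varrho^2$ for the
second. By \eqref{term}, the limits are
$$\sum_{b\in\tilde Z}\theta_b\,\frac{d\eta}{ds}(b)=0\;,\qquad
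\sum_{b\in\tilde Z}\theta_b^2\,\frac{d\eta}{ds}(b)=0\qquad
\big(\eta\in H^0(C,\OO_C(H))\big)\;.$$
The first relation shows that $H^1(\OO_C(H-2\tilde Z))\ne0$, so that
$2|Z|\ge e$. If equality holds, then this group has dimension $1$, and the two
relations are proportional. Hence the $\theta_b$ are all equal, and by
\eqref{rho} so are the $A_b$. Applying the first relation to sections pulled
back from $B$, we get $H^1(\OO_B(H-2Z))\ne0$, that is, $2Z\sim H$. This proves
Claim 7.

\medskip
We finish by comparing these bounds with the genus formula. For $q\in\Sigma$
and $l\ge1$, let $m_{q,l}$ be the number of branches of $B$ at $q$ with
contact of order at least $l$. Then $\sum m_{q,l}=3e-n$. The intersection
number of two branches at $q$ is at least the smaller of their orders of
contact. The curve $\phi(C)$ has self-intersection $2en-n^2$ and canonical
degree $n-2e$. So the genus formula gives
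$\sum m_{q,l}(m_{q,l}-1)\le2en-n^2+n-2e$, or
\begin{equation}\label{genus}
\sum m_{q,l}^2\ \le\ e^2+e-(e-n)^2\;.
\end{equation}
In the case of equality in Claim 7, the branches in $Z$ meet each other to
order greater than $\kappa$. We may then add $|Z|(|Z|-1)$ to the left side.

We split the divisor $\Ga|B$ into {\it blocks}. These are the nonempty $Z_k$
and the nonzero divisors
$$2\,\{b\mbox{ over }P_i:\ \kappa(b)\ge2l\}\;,\qquad i=1,2,\quad l\ge1\;.$$
A block of degree $\beta$ accounts for two of the numbers $m_{q,l}$, with sum
$\beta$. So it contributes at least $\beta^2/2$ to \eqref{genus}. If there is
more than one block, then Claims 6 and 7 provide two blocks of degree at least
$e$. For $\kappa\ge4$ both lie over $P$, and otherwise every block has degree
at least $e$. Since $(e^2+(e+1)^2)/2>e^2+e$, these two blocks have degree
exactly $e$. The remaining blocks have total degree $e-n$.

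Let $\Ga'$ be the normalization of $B\times_{\PP^1}\Ga$, formed with the maps
$t$ and $f$. It is defined over $\Qb$. It is irreducible, because $f$ has
monodromy group $S_3$ and is simply branched over $\infty$, where $t|B$ is
unramified. The map $\Ga'\to\Ga$ has degree $n$, has multiplicity $3$ over the
$c_i$ and $d_i$, and is unramified elsewhere. There are three cases.

\medskip\noindent{\it Case 1: there is only one block.} Then \eqref{genus}
gives $(3n-5e)^2+2e^2\le6e$. As $3\mid n$, this forces $(e,n)=(2,3)$. The
block has degree $3$, so it is some $Z_k$. By \eqref{genus}, two of its points
have the same image in $\Ga$ and the third has a different image. The function
$x|B$ has degree $2$ and has prescribed distinct values at the three points of
$E$. It is thus determined by the class $H\in{\rm Pic}^2(B)$. The third point
of $Z_k$ gives a transcendental point of $\Ga'$, rational over the field of
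definition of this class. We obtain a nonconstant map from the elliptic curve
${\rm Pic}^2(B)$ to $\Ga'$. But $\Ga'$ has genus $4$.

\medskip\noindent{\it Case 2: there are several blocks, and $B$ misses
$P_1,P_2$.} Then there are exactly two blocks, say $Z_1$ and $Z_2$, and $n=e$.
We apply automorphisms of $\C$ which fix the algebraic closure of $\Q(p_2)$
and move $p_1$ to infinitely many different points. They give infinitely many
maps $B\to\PP^1$ of degree $e$, conjugate to $x$, which agree at the $2e$
points of $E+Z_2$.

Write each of these maps as a pair of sections of a line bundle of degree $e$.
The determinant of any two distinct pairs has divisor exactly $E+Z_2$.
Comparing three maps, we see that the line bundles are isomorphic. By Cramer's
rule, all the pairs then lie in one pencil. Sending $(b,x)\in\Ga'$ to the
member of the pencil with value $x$ at $b$ defines a map $\Ga'\to\PP^1$.
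Infinitely many of its fibers are conjugates of $Z_1$. So it has degree $e$,
and $\Ga'\to D$ factors through it and a double cover $\PP^1\to D$.

The map $\Ga'\to D$ has even multiplicities only over $P_1,P_2$, so this
double cover is $\Ga\to D$. Hence all the points of $Z_1$ have the same image
in $\Ga$. Now \eqref{genus} gives $e^2+e^2/2\le e^2+e$, which contradicts
$e=n\ge3$.

\medskip\noindent{\it Case 3: there are several blocks, and $B$ passes
through a pinch point.} Then equality holds in Claim 7. With $m=|Z|=e/2$, the
sharpened form of \eqref{genus} gives
$$m(m-1)+(e-n)^2\le2m\;.$$
The blocks of degree less than $e$ lie over the pinch points, so $e-n$ is even
and nonnegative. Thus $6\mid n$ and $m\ge3$. It follows that $m=3$ and
$e=n=6$. There are exactly two blocks, and both are equivalent to $H$ by Claims
6 and 7. By \eqref{onB}, we get $F\sim H\sim2Z$. So $Z$ is linearly equivalent
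to its complement $Z'$ in the six-point fiber of $t|B$ over $f(P)$.

We can write $B=\C/\Lambda'$, where $\Lambda'$ has index $2$ in
$\Lambda=\Z[\omega]$, so that $t$ is the quotient map by
$\Lambda\rtimes\mu_3$. Our fiber consists of three pairs
$\omega^lb+\Lambda/\Lambda'$, $l=0,1,2$. If $Z$ contained one point of each
pair, the sums of $Z$ and $Z'$ would differ by the nonzero element of
$\Lambda/\Lambda'$. So $Z$ contains $2$, $1$ and $0$ points of the three
pairs, in some order, and Abel's theorem gives $2(1-\omega)b\in\Lambda$.

Hence $b\in b_0+\frac12\Lambda$ for some $b_0\in(1-\omega)^{-1}\Lambda$. The
half-turn about $b_0$ induces an involution of the $t$-line which fixes
$f(P)$, fixes one of the $v_i$, and exchanges the other two. Now
$f(P)\in\Q(\sqrt2)$, whereas the $v_i$ are permuted cyclically by a Galois
automorphism over $\Q(\sqrt2)$. So $f(P)$ is fixed by all three such
involutions. They generate a group $S_3$ of M\"obius transformations, which
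has no fixed point. This last contradiction proves the theorem.
\end{proof}

\medskip\noindent{\it Remark:\/} Hyperbolicity is open in the classical
topology \cite{Br}. So the corollary yields a nonempty open set of hyperbolic
surfaces in the moduli space of simply connected numerical Godeaux surfaces,
and in particular examples defined over $\Qb$. Our argument concerns only the
smoothings of $X_0$. We do not determine here whether they are deformation
equivalent to Barlow's surface.

\end{document}
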